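\documentclass[11pt]{article}
\usepackage{amsfonts, amsmath, amssymb, amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage[nameinlink]{cleveref}

\title{Line transversals to cross-intersecting families of convex sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand*{\eqdef}{\stackrel{\mbox{\normalfont\tiny def}}{=}}
\newcommand*{\R}{\mathbb{R}}
\newcommand*{\Q}{\mathbb{Q}}
\newcommand*{\F}{\mathbb{F}}
\newcommand*{\cA}{\mathcal{A}}
\newcommand*{\cB}{\mathcal{B}}
\newcommand*{\one}{\mathbf{1}}
\DeclareMathOperator{\conv}{conv}

\begin{document}
\maketitle
\begin{abstract}
Given two finite families of convex sets in $\R^3$ such that every member of the first meets every member of the second, we show that some line meets a constant fraction of one of the two families.
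This confirms a conjecture that goes back to Mart\'inez-Sandoval, Rold\'an-Pensado and Rubin, and that was known when the two families coincide and for sets of special shapes.
It is enough to assume that a positive fraction of the pairs intersect.
\end{abstract}

\section{Introduction}

Two finite families $\cA$ and $\cB$ of convex sets are \emph{cross-intersecting} if
\[
A\cap B\neq\emptyset\qquad\text{for all }A\in\cA\text{ and }B\in\cB.
\]
On the real line, one of two cross-intersecting families has a common point.
By projecting, we see that in $\R^3$ there is a plane that meets all members of one of the families.

Mart\'inez-Sandoval, Rold\'an-Pensado and Rubin \cite{mrr} asked whether the plane can be replaced by a bounded number of lines.
The fractional form of their question is the conjecture that a single line meets a constant fraction of $\cA$ or a constant fraction of $\cB$; see \cite[Conjecture~1.6]{rubin} and the survey of B\'ar\'any and Kalai \cite{barany_kalai}.
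The usual tools do not apply, since line transversals in $\R^3$ admit neither a $(p,q)$-theorem \cite{akmm} nor weak $\varepsilon$-nets \cite{cgh}.

Earlier results treat special cases.
B\'ar\'any \cite{barany} considered pairwise intersecting cylinders, and B\'ar\'any and Dillon \cite{barany_dillon} considered flat sets lying in parallel planes.
The closest work is that of Rubin \cite{rubin}, who proved the conjecture in the case $\cA=\cB$.
Two families bring a new difficulty.
Pairwise intersecting lines are concurrent or coplanar, whereas cross-intersecting lines can also form the two rulings of a quadric.
So one must deal with very thin convex sets that follow these rulings.

\paragraph{Cross-intersecting families.}
We prove the conjecture in full. It is the case $\alpha=1$ of the following result.
\begin{theorem}\label{thm:main}
There are constants $c,C>0$ with the following property.
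Let $\cA$ and $\cB$ be finite nonempty families of convex sets in $\R^3$, and suppose that $A\cap B\ne\emptyset$ for at least $\alpha|\cA||\cB|$ pairs $(A,B)\in\cA\times\cB$.
Then some line meets at least $c\alpha^C|\cA|$ members of $\cA$, or at least $c\alpha^C|\cB|$ members of~$\cB$.
\end{theorem}

Applying the theorem repeatedly to the sets that have not been met yet, we obtain the following.
\begin{corollary}\label{cor:log}
If two cross-intersecting families in $\R^3$ have $n$ members in total, then one of them can be pierced by $O(\log n)$ lines.
\end{corollary}

\paragraph{Arrays of points.}
The heart of the matter is a Ramsey-type statement.
We say that a line \emph{meets a row} of an array of points if it meets the convex hull of that row, and likewise for columns.
\begin{theorem}[Array theorem]\label{thm:array}
There is a $K$ such that, for every $K\times K$ array of points in $\R^3$, some line meets five rows or five columns.
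\end{theorem}

The central step of the proof loosely parallels an idea of Bukh and Jeffs \cite{bukh_jeffs}.
To count nerves of convex sets, they project to a line, record how the resulting intervals overlap, and then find an intersection inside the fiber over a common point.
A linear projection of $\R^3$ yields only a plane in this way.
We project instead by a ratio of two quadratic forms.
The fibers are then doubly ruled quadrics, and a common point of the intervals yields a line.
In \Cref{sec:pencil} this shows that a counterexample must lie infinitesimally close to a quadric.
In \Cref{sec:quadric} we repeat the argument on an infinitesimal scale and reach a contradiction.

Several ingredients are borrowed.
The passage from five sets to many is Matou\v{s}ek's argument from \cite{matousek}.
Coordinates for the projection come from Forster's theorem \cite{forster}.
The use of Ramsey's theorem to produce rapidly increasing coordinates is in the spirit of Bukh, Loh and Nivasch \cite{bln}.
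Comparing lines with the quadric through three of them goes back at least to the work of Pach, Pollack and Welzl \cite{ppw} on weavings.

\section{From five sets to many: proof of \texorpdfstring{\Cref{thm:main}}{Theorem 1}}
We prove \Cref{thm:main} assuming \Cref{thm:array}, whose proof occupies the next three sections.

Fix a point $p(A,B)\in A\cap B$ for each intersecting pair.
Pick $A_1,\dotsc,A_K\in\cA$ and $B_1,\dotsc,B_K\in\cB$ uniformly and independently.
By two applications of Jensen's inequality, all $K^2$ pairs $(A_i,B_j)$ intersect with probability at least $\alpha^{K^2}$.
When they do, \Cref{thm:array} applies to the array of the points $p(A_i,B_j)$.
Thus, after possibly exchanging $\cA$ and $\cB$, with probability at least $\gamma\eqdef\alpha^{K^2}/(2K^5)$ all the pairs intersect and the first five rows are met by a line.
Fix $B_1,\dotsc,B_K$ for which the conditional probability is at least $\gamma$.
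Define
\[
P(A)\eqdef\conv\{p(A,B_1),\dotsc,p(A,B_K)\}\subseteq A
\]
if $A$ meets every $B_j$, and $P(A)\eqdef\emptyset$ otherwise.
Five random sets $P(A)$ have a line transversal with probability at least $\gamma$.

Now sample $m$ sets $P(A)$ independently.
The space of lines is covered by three copies of $\R^4$, and whether a line meets the convex hull of $K$ given points is decided by the signs of boundedly many polynomials of bounded degree.
By the bound on the number of sign patterns \cite{pollack_roy}, at most $C_1m^4$ subsets of $[m]$ occur as the set of all samples met by some line, where $C_1$ depends only on $K$.

Suppose that every line meets $P(A)$ for at most $|\cA|/(2m)$ members $A$.
If five of the samples have a transversal, choose one that depends only on these five.
It misses all the other samples with probability at least $1/2$.
Hence $\frac{\gamma}{2}\binom m5\le C_1m^4$.
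This fails for $m=\lceil C_2/\gamma\rceil$ with $C_2$ a large constant, and \Cref{thm:main} follows with $C=K^2$.

\section{Homogeneous arrays}\label{sec:homogeneous}
From now on we suppose that \Cref{thm:array} fails for every $K$.
Having a line transversal is a closed condition, so we may perturb the counterexamples until no four points are coplanar.
We then replace each point $p$ by the vector $(1,p)\in\R^4$.

Henceforth a \emph{line} is a two-dimensional linear subspace, and it \emph{meets} a set of vectors if it contains a nonzero nonnegative combination of them.
Call an array of vectors \emph{bad} if every four entries are linearly independent and no line meets five rows or five columns.
There are arbitrarily large bad arrays.
Badness is preserved by passing to subarrays, by invertible linear maps, and by multiplying entries by positive scalars.

\paragraph{Splitting an array.}
Call an array of unit vectors in $\R^4$ \emph{balanced} if the average of $uu^{\mathsf T}$ over its entries $u$ has all eigenvalues in $[0.24,0.26]$.

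\begin{proposition}\label{prop:balanced}
In a balanced array, some row or column has rank at least $3$, or some $2\times2$ subarray has rank $4$.
\end{proposition}
\begin{proof}
Suppose not.
We first show that the spans of all rows, or the spans of all columns, contain a common one-dimensional subspace $Z$.
This is clear if some row has rank $1$, so assume that all rows have rank $2$.
For any two nonconstant functions on a set, there is a pair of points that both functions distinguish.
So for any two rows there are two columns whose entries span each of these rows.
These four entries are dependent, so the two spans intersect nontrivially.
The spans of the rows are thus pairwise intersecting projective lines.
They are not coplanar because the array is balanced, and so they are concurrent.

By symmetry, say that $Z$ lies in the span of every column.
Let $w_j$ be the fraction of the entries of column $j$ that lie in $Z$.
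Since the array is balanced, the mean $w$ of the $w_j$ is at most $0.26$, and at least a $0.24$ fraction of the entries lie outside any given hyperplane.
Take a hyperplane containing $Z$ and row $i$.
It contains the whole of column $j$ unless the entry at $(i,j)$ lies in $Z$.
Averaging over $i$, we obtain
\[
0.24\le \mathbb E_j\, w_j(1-w_j)\le w(1-w)<0.2,
\]
a contradiction.
\end{proof}

Cut a $2k\times2k$ array into four $k\times k$ blocks, indexed by $(a,b)\in\{1,2\}^2$.
Each block contains one corner of the array.
We say that the array is \emph{$\varepsilon$-split} if some positive multiples of the four corners form a basis whose coordinates $c_{ab}$ satisfy
\[
|c_{a'b'}(p)|<\varepsilon\, c_{ab}(p)\qquad\text{for all $p$ in block $(a,b)$ and all $(a',b')\neq(a,b)$}.
\]

\begin{proposition}\label{prop:split}
For all $k$ and $\varepsilon>0$, every sufficiently large square bad array has an $\varepsilon$-split $2k\times2k$ subarray.
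\end{proposition}
\begin{proof}
Forster's theorem \cite{forster} states that, for any set of at least four vectors in $\R^4$ of which every four are independent, there is an invertible linear map after which the corresponding unit vectors $u$ have average $uu^{\mathsf T}$ equal to $I/4$.
So we may assume that our array consists of such unit vectors.

Choose $N$ rows and $N$ columns uniformly and independently.
By Chebyshev's inequality, there is an absolute constant $N$ for which the resulting array is balanced with probability at least $1/2$.
By \Cref{prop:balanced} and compactness, there is an $\eta>0$ such that every balanced $N\times N$ array has either three entries in one row or column that span a parallelepiped of volume at least $\eta$, or a $2\times2$ subarray whose determinant is at least $\eta$ in absolute value.

A uniformly random line meets a triple of the first kind with probability $\Omega(\eta)$.
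Since no line meets five rows or five columns, only $O(1/\eta)$ rows and columns contain such a triple.
If the array is large, the sample avoids them with probability at least $3/4$.
Hence a positive fraction of all quadruples $i<i'$, $j<j'$ give a determinant of absolute value at least $\eta$.

Partition the sphere into finitely many cells of diameter at most $\varepsilon'$.
For a positive fraction of the quadruples, the four entries moreover lie in four prescribed cells.
A $4$-partite $4$-uniform hypergraph of fixed positive density with sufficiently large parts contains a complete one with parts of size $k$ \cite{erdos}.
This gives a $2k\times2k$ subarray in which each block lies in one cell and the corners have determinant at least $\eta$ in absolute value.
By Cramer's rule it is $\varepsilon$-split, provided that $\varepsilon'$ is small enough.
\end{proof}

\paragraph{Passing to a limit.}
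We use the standard construction of indiscernibles \cite{em}.
By the product Ramsey theorem \cite{grs} and the compactness theorem of first-order logic, there are an elementary extension $\F$ of the ordered field $\R$ and an array $(p_{ij})_{i,j\in\Q}$ of vectors in $\F^4$ with two properties.
\begin{itemize}
\item[(i)] Every finite subarray is bad.
\item[(ii)] The array is \emph{homogeneous}: any two finite subarrays of the same shape satisfy the same first-order formulas with real parameters.
\end{itemize}
\Cref{prop:split} is a first-order statement for each $k$ and $\varepsilon$, so it holds over $\F$.
By homogeneity, \emph{every} $2k\times2k$ subarray is $\varepsilon$-split for every real $\varepsilon>0$.

From now on asymptotic notation refers to $\F$.
We write $x=O(y)$ if $|x|\le r|y|$ for some real $r>0$, and $x=o(y)$ or $x\ll y$ if this holds for every real $r>0$.
We write $x\asymp y$ if $x=O(y)$ and $y=O(x)$, and $x\approx y$ if $x=(1+o(1))y$.
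For positive $x$ and $y$, we write $x\prec y$ if $x<y$ and $x\not\approx y$.
Recall that every $x=O(1)$ differs from a unique real number by $o(1)$.

An object is \emph{defined from} a finite subarray if it is a semialgebraic function, with real coefficients, of the entries of that subarray.
By homogeneity, inequalities and asymptotic relations between such objects depend only on the relative order of the rows involved and on the relative order of the columns involved.
In the course of the proof we \emph{fix} finitely many rows and columns, and let $i$ and $j$ range over open intervals that contain no fixed index.
Coordinates will always be defined from the fixed rows and columns.

\begin{proposition}\label{prop:principle}
A line defined from the subarray on $I\times J$ meets no row outside $I$ and no column outside $J$.
\end{proposition}
\begin{proof}
If it met row $i\notin I$, then by homogeneity it would meet all rows in the same gap of $I$ as $i$, and in particular five rows. Columns are symmetric.
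\end{proof}

\paragraph{Coordinates.}
Fix rows $0,1$ and columns $0,1$.
Use $p_{00},p_{01},p_{10},p_{11}$ as a basis, and call the corresponding coordinates $c_{11},c_{12},c_{21},c_{22}$.
We regard a vector as the $2\times2$ matrix $(c_{ab})$, and define
\[
\sigma_b\eqdef c_{2b}/c_{1b},\qquad \tau_a\eqdef c_{a2}/c_{a1}.
\]

\begin{proposition}\label{prop:separation}
Let $i,i',j,j'\in(0,1)$. All coordinates of $p_{ij}$ are positive.
If $i<i'$, then $\sigma_b(p_{ij})\ll\sigma_b(p_{i'j'})$ for $b=1,2$.
If $j<j'$, then $\tau_a(p_{ij})\ll\tau_a(p_{i'j'})$ for $a=1,2$.
\end{proposition}
\begin{proof}
The entry $p_{ij}$ lies in block $(a,b)$ of some subarray whose corners are our basis vectors.
As this subarray is split, $c_{ab}(p_{ij})>0$.
If $i<i'$, we can arrange that $p_{ij}$ is in block $(1,b)$ and $p_{i'j'}$ is in block $(2,b)$.
The ratio $\sigma_b(p_{ij})/\sigma_b(p_{i'j'})$ does not change when the basis is rescaled, so it is less than $\varepsilon^2$ for every real $\varepsilon>0$.
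The claim about $\tau_a$ is symmetric.
\end{proof}

This situation has two symmetries.
\emph{Transposition} exchanges rows with columns and $c_{12}$ with $c_{21}$.
\emph{Reversal} reverses the order of the rows and exchanges $c_{1b}$ with $c_{2b}$.

\section{Projecting along quadrics}\label{sec:pencil}
The projection that we use is
\[
q\eqdef\frac{c_{11}c_{22}}{c_{12}c_{21}}=\frac{\sigma_2}{\sigma_1}=\frac{\tau_2}{\tau_1}.
\]
For $l_1,l_2>0$, let $L(l_1,l_2)$ be the kernel of the map
\[
\pi(c)\eqdef(c_{12}-l_1c_{11},\ c_{22}-l_2c_{21}).
\]
This line belongs to one ruling of the fiber $q=l_2/l_1$, and we call $l_2/l_1$ its \emph{level}.
The transposed line $L'(l_1,l_2)$, given by $\sigma_1=l_1$ and $\sigma_2=l_2$, belongs to the other ruling.

A positive vector $x$ is \emph{left} of $L(l_1,l_2)$ if $\tau_a(x)\ll l_a$ for $a=1,2$, and is \emph{right} of it if $\tau_a(x)\gg l_a$ for $a=1,2$.
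The level of a chord from $x$ to $y$ is $h(x,y)\eqdef\sigma_2(y)/\sigma_1(x)$.
The transposed notions use $\sigma_b$ in place of $\tau_a$, and $h'(x,y)\eqdef\tau_2(y)/\tau_1(x)$.

The levels of two edges of a triangle bound an interval.
The first two parts of the next statement say that the fiber over a point inside this interval contains lines that meet the triangle.

\begin{proposition}\label{prop:hit}
Let $x,y,p$ be positive vectors.
Suppose that $x$ is left and $y$ is right of the line $L=L(l_1,l_2)$ of level $\lambda$.
Then $L$ meets $\{x,p,y\}$ in each of the following cases, where ``between'' refers to $\prec$.
\begin{itemize}
\item[(i)] $p$ is right of $L$, and $\lambda$ is between $h(x,y)$ and $h(x,p)$.
\item[(ii)] $p$ is left of $L$, and $\lambda$ is between $h(x,y)$ and $h(p,y)$.
\item[(iii)] $h(x,y)\prec\lambda$, $\tau_1(p)\le l_1$ and $\tau_2(p)\ge l_2$.
\item[(iv)] $h(x,y)\succ\lambda$, $\tau_1(p)\ge l_1$ and $\tau_2(p)\le l_2$.
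\end{itemize}
\end{proposition}
\begin{proof}
The map $\pi$ sends a left vector $x$ to the negative quadrant, with slope $\approx\lambda\sigma_1(x)$.
It sends a right vector $y$ to the positive quadrant, with slope $\approx\sigma_2(y)$.
In case (i), $-\pi(x)$ is therefore in the cone spanned by $\pi(p)$ and $\pi(y)$. Case (ii) is similar.
In case (iii), the cone spanned by $-\pi(x)$ and $-\pi(y)$ contains the closed upper left quadrant, which contains $\pi(p)$.
In case (iv), the same holds with the lower right quadrant.
\end{proof}

Fix rows $i_0<i_1$ and columns $j_0<j_1$ in $(0,1)$, and let $i\in(i_0,i_1)$ and $j\in(j_0,j_1)$.
Write
\begin{equation}\label{eq:ends}
a_i^-\eqdef p_{ij_0},\qquad a_i^+\eqdef p_{ij_1},\qquad b_j^-\eqdef p_{i_0j},\qquad b_j^+\eqdef p_{i_1j},
\end{equation}
and set $h_i\eqdef h(a_i^-,a_i^+)$ and $h'_j\eqdef h'(b_j^-,b_j^+)$.
Transposition exchanges these two sequences, and reversal replaces each of them by its reciprocal.

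\begin{proposition}\label{prop:levels}
We have $h_i\approx h_j'$ for all $i$ and $j$.
\end{proposition}
\begin{proof}
Suppose not. By homogeneity and transposition, we may assume that $h_i\prec h'_j$ for all $i,j$.
Both sequences are weakly monotone, again by homogeneity.
Fix a row $i^*$ and a column $j^*$.
Restrict $i$ to a side of $i^*$ on which $h_i\le h_{i^*}$, and restrict $j$ to a side of $j^*$ on which $h'_j\ge h'_{j^*}$.
With $\lambda_0\eqdef(h_{i^*}h'_{j^*})^{1/2}$ we have $h_i\prec\lambda_0\prec h'_j$.
Applying both symmetries if necessary, we may also assume that
\begin{equation}\label{eq:product}
h_ih'_j\le\lambda_0^2\qquad\text{for all }i,j.
\end{equation}
Choose a real $\mu>1$ such that $\lambda\eqdef\mu^2\lambda_0$ still satisfies $\lambda\prec h'_j$.

We first find a line of level $\lambda$ next to any given row $i'$ in the range.
Take five columns in the range.
Let $n_1$ be the minimum of $\sigma_1(p_{i'j})$ and let $n_2$ be the maximum of $\sigma_2(p_{i'j})$ over these columns.
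If $n_2/n_1\le\lambda$, then $L'(n_1,n_2)$ meets all five columns by the transpose of \Cref{prop:hit}(iv).
So $n_2/n_1>\lambda>h_{i'}$.
Hence the segment from $(n_1,n_2)$ to $(\sigma_1(a_{i'}^-),\sigma_2(a_{i'}^+))$ contains a unique point $(l_1,l_2)$ with $l_2/l_1=\lambda$.
By \Cref{prop:separation}, the rows before $i'$ are left of $L'(l_1,l_2)$, and the rows after $i'$ are right of it.

By \Cref{prop:principle}, this line misses every column $j$ that was not used to define it.
Given $i$, choose $i'<i$.
As $\lambda\prec h'_j$, the transpose of \Cref{prop:hit}(i) rules out $h'(b_j^-,p_{ij})\prec\lambda$.
Choosing $i'>i$ and using part (ii), we similarly rule out $h'(p_{ij},b_j^+)\prec\lambda$.
Thus
\begin{equation}\label{eq:wedge}
\tau_2(p_{ij})\ge\mu\lambda_0\,\tau_1(b_j^-)\qquad\text{and}\qquad\tau_2(b_j^+)\ge\mu\lambda_0\,\tau_1(p_{ij}).
\end{equation}
By homogeneity, \eqref{eq:wedge} holds for all $i$ and $j$ in the range.

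Finally, take one column $j$ and five rows.
Let $l_1$ be the maximum of $\tau_1(p_{ij})$ and let $l_2$ be the minimum of $\tau_2(p_{ij})$ over these rows.
By \eqref{eq:wedge} and \eqref{eq:product},
\[
l_2/l_1\ge\mu^2\lambda_0^2/h'_j\ge\mu^2h_i\succ h_i
\]
for each of the five rows.
So $L(l_1,l_2)$ meets all five by \Cref{prop:hit}(iii), a contradiction.
\end{proof}

In particular, $h_i\approx h_{i'}$ for all $i,i'$.
We fix one more row, restrict $i$ to one side of it, and rescale $c_{22}$ so that $h_i\approx1$.
We also scale every entry so that $c_{11}=1$.
Set $s_i\eqdef\sigma_1(a_i^-)$ and $t_j\eqdef\tau_1(b_j^-)$.
Then $s_i\ll s_{i'}$ for $i<i'$, and $t_j\ll t_{j'}$ for $j<j'$.

\begin{proposition}\label{prop:near}
For all $i$ and $j$ we have, coordinate by coordinate,
\[
p_{ij}\approx\begin{pmatrix}1&t_j\\ s_i&s_it_j\end{pmatrix}.
\]
\end{proposition}
\begin{proof}
Take $j'<j$ and a real $\nu>0$.
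The line $L\bigl(\tau_1(b^-_{j'}),\nu\tau_2(b^+_{j'})\bigr)$ has level $\approx\nu$, and it misses row $i$ by \Cref{prop:principle}.
The vector $a_i^-$ is left of it, while $p_{ij}$ and $a_i^+$ are right of it.
Since $\nu$ is arbitrary, \Cref{prop:hit}(i) forces $h(a_i^-,p_{ij})\approx1$. That is, $\sigma_2(p_{ij})\approx s_i$.
Taking $j'>j$ and using part (ii), we get $\sigma_1(p_{ij})\approx\sigma_2(a_i^+)\approx s_i$.
By transposition, $\tau_1(p_{ij})\approx\tau_2(p_{ij})\approx t_j$.
\end{proof}

\section{Arrays near a quadric: proof of \texorpdfstring{\Cref{thm:array}}{Theorem 3}}\label{sec:quadric}
We keep $s_i$ and $t_j$ as they are.
Fix new rows $i_0<i_1$ and new columns $j_0<j_1$ inside the ranges where \Cref{prop:near} holds.
Let $i$ and $j$ range between them, and redefine $a_i^\pm$ and $b_j^\pm$ by \eqref{eq:ends}.

\paragraph{Local coordinates.}
The \emph{local coordinates} at $(i,j)$ are $c_{11}$, $c_{12}/t_j$, $c_{21}/s_i$ and $c_{22}/(s_it_j)$.
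When working at $(i,j)$, we abbreviate
\[
p=p_{ij},\quad a^-=a_i^-,\quad a^+=(t_j/t_{j_1})\,a_i^+,\quad b^-=b_j^-,\quad b^+=(s_i/s_{i_1})\,b_j^+.
\]
In local coordinates, up to additive errors $o(1)$, these five vectors are
\begin{equation}\label{eq:five}
p=\begin{pmatrix}1&1\\1&1\end{pmatrix},\ \
a^-=\begin{pmatrix}1&0\\1&0\end{pmatrix},\ \
a^+=\begin{pmatrix}0&1\\0&1\end{pmatrix},\ \
b^-=\begin{pmatrix}1&1\\0&0\end{pmatrix},\ \
b^+=\begin{pmatrix}0&0\\1&1\end{pmatrix}.
\end{equation}
Let $G_{ij}\eqdef|\det(a^-,a^+,b^-,b^+)|$, computed in local coordinates.
It is positive because the array is bad.

A linear change of coordinates, defined from fixed rows and columns, is \emph{admissible} for given ranges of $i$ and $j$ if it equals $I+o(1)$ when written in the local coordinates at each $(i,j)$ in these ranges.
Such a change preserves \eqref{eq:five}, and multiplies the determinant above by $1+o(1)$.
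The symbol $G_{ij}$ always refers to the original coordinates. The remaining notation refers to an arbitrary admissible system.

Write $c_{1*},c_{2*}$ for the rows and $c_{*1},c_{*2}$ for the columns of the matrix $(c_{ab})$, all regarded as column vectors.
By \eqref{eq:five}, the span of $a_i^\pm$ has an equation $c_{2*}=M_ic_{1*}$, and the span of $b_j^\pm$ has an equation $c_{*2}=N_jc_{*1}$.
In local coordinates at $(i,j)$, the two matrices become
\[
M=\frac1{s_i}\begin{pmatrix}(M_i)_{11}&(M_i)_{12}\,t_j\\ (M_i)_{21}/t_j&(M_i)_{22}\end{pmatrix},\qquad
N=\frac1{t_j}\begin{pmatrix}(N_j)_{11}&(N_j)_{12}\,s_i\\ (N_j)_{21}/s_i&(N_j)_{22}\end{pmatrix},
\]
and both are $I+o(1)$.
We measure how far they are from being scalar by
\begin{align*}
(x_{-1},x_0,x_1)&\eqdef(M_{21},\ M_{22}-M_{11},\ -M_{12}),&\kappa&\eqdef\max_e|x_e|,\\
(y_{-1},y_0,y_1)&\eqdef(N_{21},\ N_{22}-N_{11},\ -N_{12}),&\kappa'&\eqdef\max_e|y_e|.
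\end{align*}
Note that $x_e$ is $t_j^e$ times a function of $i$, and that $y_e$ is $s_i^e$ times a function of $j$.

For any two $2\times2$ matrices $M$ and $N$, with $x_e$ and $y_e$ given by the same formulas, put
\begin{equation}\label{eq:delta}
\Delta(M,N)\eqdef(x_{-1}+N_{11}x_0+x_1\det N)-(y_{-1}+M_{11}y_0+y_1\det M).
\end{equation}
Let $v_1,v_2$ be the vectors on the line $c_{*2}=Nc_{*1}$ whose first columns are $(1,0)$ and $(0,1)$.
Expanding the determinant shows that
\begin{equation}\label{eq:det}
\det(\pi v_1,\pi v_2)=\Delta(M,N),\qquad\text{where }\pi(c)=c_{2*}-Mc_{1*}.
\end{equation}
In particular, $G_{ij}\approx|\Delta(M,N)|$ for our two matrices.

\paragraph{Forced cancellation.}
We now show that the two brackets in \eqref{eq:delta} nearly cancel, whichever admissible coordinates are used.

\begin{proposition}\label{prop:cancel}
In every admissible system we have $G_{ij}\ll\kappa\approx\kappa'$.
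\end{proposition}
\begin{proof}
By homogeneity and transposition, we may assume that $\kappa'\le\kappa$ for all $i,j$. Then $\kappa>0$, since $G_{ij}>0$.
By homogeneity, there are $e,f\in\{-1,0,1\}$ such that $\kappa=\rho_it_j^f$ and $\kappa'=\rho'_js_i^e$ for all $i,j$.
Thus $\rho'_j/t_j^f\le\rho_i/s_i^e$ for all $i,j$.
Fix a row $i^*$, let $T\eqdef\rho_{i^*}/s_{i^*}^e$, and restrict $i$ to a side of $i^*$ on which $\rho_i/s_i^e\ge T$.
Then
\[
\delta\eqdef Ts_i^et_j^f\qquad\text{satisfies}\qquad\kappa'\le\delta\le\kappa\ll1.
\]
The point of this choice is that $\delta$ is a monomial in both variables.
Define
\[
E_{-1}\eqdef\begin{pmatrix}0&0\\1&0\end{pmatrix},\qquad
E_0\eqdef\begin{pmatrix}0&0\\0&1\end{pmatrix},\qquad
E_1\eqdef\begin{pmatrix}0&-1\\0&0\end{pmatrix},
\]
and $\one\eqdef(1,1)$. Each of the three matrices $E$ satisfies $\det(\one,E\one)=1$.

We work in local coordinates at $(i,j)$.
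Write $p=\xi b^-+\xi'b^++w$, where $w$ has zero first column.
Then $\xi\approx\xi'\approx1$.
Let $(w_1,w_2)$ be the second column of $w$, and let $d\eqdef\max(|w_1|,|w_2|)$.
We shall use that the triangle $z_1z_2z_3$ in the plane contains the origin whenever $\det(z_1,z_2)$, $\det(z_2,z_3)$ and $\det(z_3,z_1)$ have the same nonzero sign.

\smallskip\noindent\emph{Step 1: $d\ll\delta$.}
Suppose that $d\ge r\delta$ for a real $r>0$.
Choose $\nu\in\{1,2\}$ so that $W\eqdef w_2-\nu w_1$ satisfies $|W|\ge d/3$.
For a real $\theta$, consider the kernel of
\[
\pi(c)\eqdef c_{2*}-(\nu I+\theta\delta E_f)\,c_{1*}.
\]
Before passing to local coordinates, this line has the matrix $s_i(\nu I+\theta Ts_i^eE_f)$, which does not involve column $j$.
So it misses column $j$, by \Cref{prop:principle}.

We have $\pi b^-=-\nu\one+o(1)$, $\pi b^+=\one+o(1)$ and $\pi w=(0,W)+o(d)$.
Since $\kappa'\le\delta$, formulas \eqref{eq:delta} and \eqref{eq:det} give
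\[
D\eqdef\det(\pi b^-,\pi b^+)=(\theta-\theta_0)\delta+o(\delta)
\]
for some real $\theta_0$ that does not depend on $\theta$. Moreover,
\begin{align*}
\det(\pi b^-,\pi p)&=\xi'D-\nu W+o(d),\\
\det(\pi p,\pi b^+)&=\xi D-W+o(d),\\
\det(\pi b^+,\pi b^-)&=-D.
\end{align*}
Choose $\theta$ so that $\theta-\theta_0$ has the sign of $W$ and absolute value $r/10$.
All three determinants then have the sign of $-W$.
So the line meets column $j$, a contradiction.

\smallskip\noindent\emph{Step 2: $G_{ij}\ll\delta$.}
Suppose that $|\Delta(M,N)|\ge r\delta$ for a real $r>0$.
For a real $\theta$, consider the kernel of
\[
\pi'(c)\eqdef c_{*2}-(N+\theta\delta E_e)\,c_{*1}.
\]
Before passing to local coordinates, this line has the matrix $N_j+\theta Tt_j^{f+1}E_e$, which does not involve row $i$.
So it misses row $i$.

We have $\pi'a^-=-\one+o(1)$ and $\pi'a^+=\one+o(1)$.
By Step~1, $\pi'p=-\theta\delta E_e\one+o(\delta)$.
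Using the transpose of \eqref{eq:det} and the antisymmetry of $\Delta$ for the last line, we obtain
\begin{align*}
\det(\pi'a^-,\pi'p)&=\theta\delta+o(\delta),\\
\det(\pi'p,\pi'a^+)&=\theta\delta+o(\delta),\\
\det(\pi'a^+,\pi'a^-)&\approx\Delta(M,N+\theta\delta E_e)=\Delta(M,N)-\theta\delta+o(\delta).
\end{align*}
If $\theta$ has the sign of $\Delta(M,N)$ and $|\theta|=r/2$, then all three have the same sign.
So the line meets row $i$, a contradiction.

\smallskip
Thus $G_{ij}\ll\kappa$.
This relation does not involve $i^*$, so it holds on the whole original range.
Finally, no two nonzero terms among $x_{-1},x_0,x_1$ have the same order of magnitude.
Indeed, by homogeneity they would do so for all $j$, whereas their ratio is a nonzero power of $t_j$ times a function of $i$.
The same applies to $y_{-1},y_0,y_1$.
So the two brackets in \eqref{eq:delta} have absolute values $\approx\kappa$ and $\approx\kappa'$.
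Their difference is $o(\kappa)$, whence $\kappa\approx\kappa'$.
\end{proof}

\paragraph{The quadric through three rows.}
It remains to find admissible coordinates in which such cancellation is impossible.
Fix rows $k_1<k_2<k_3$ in the range of $i$.
In local coordinates at $(i,j)$, the matrix $M_k$ becomes $(s_k/s_i)(I+o(1))$.
Hence the substitution
\[
(c_{1*},\ c_{2*})\longmapsto(c_{1*}-M_{k_3}^{-1}c_{2*},\ c_{2*}-M_{k_1}c_{1*})
\]
is admissible for $k_1<i<k_3$.
If $M'$ is the new matrix of row $k_2$, then the further substitution $c_{2*}\mapsto s_{k_2}(M')^{-1}c_{2*}$ is admissible too.
In the resulting coordinates, the spans of $a_k^\pm$ for $k=k_1,k_2,k_3$ are
\[
c_{2*}=0,\qquad c_{2*}=s_{k_2}c_{1*},\qquad c_{1*}=0.
\]

We can now express the $y_e$ through $G$.
For each of the three rows $k$, the determinant of $a_k^-$, $(t_j/t_{j_1})a_k^+$, $b^-$ and $b^+$ in local coordinates at $(i,j)$ has absolute value $\approx(s_k/s_i)G_{kj}$.
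Computing it from the equations above, we get $\approx|y_{-1}|$ for $k=k_1$, and $\approx(s_k/s_i)^2|y_1|$ for $k=k_3$.
At $i=k_2$ we have $M=I$, so that $\Delta(M,N)=-(y_{-1}+y_0+y_1)$.
With
\[
g_1\eqdef\frac{s_{k_1}}{s_{k_2}}G_{k_1j},\qquad g_2\eqdef G_{k_2j},\qquad g_3\eqdef\frac{s_{k_2}}{s_{k_3}}G_{k_3j},
\]
these three facts read
\begin{equation}\label{eq:lagrange}
|y_{-1}|\approx g_1\frac{s_{k_2}}{s_i},\qquad|y_1|\approx g_3\frac{s_i}{s_{k_2}},\qquad|y_{-1}+y_0+y_1|\approx g_2\ \text{ at }i=k_2.
\end{equation}
Since $y_0$ does not depend on $i$, it follows that $y_0=O(g_1+g_2+g_3)$.

\paragraph{Proof of \Cref{thm:array}.}
Say that $G$ is \emph{monomial in $s$} if there is an $e\in\{-1,0,1\}$ such that $G_{ij}/s_i^e\asymp G_{i'j}/s_{i'}^e$ for all $i,i'\in(i_0,i_1)$ and all $j$.
By homogeneity, it suffices that this holds for one choice of $i\ne i'$ and $j$.
Being monomial in $t$ is defined by transposition.

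Suppose that $G$ is monomial in $s$.
If $e\le0$, take $i\in(k_1,k_2)$. Then $g_1s_{k_2}/s_i$, $g_2$ and $g_3$ are all $O(G_{ij})$.
If $e=1$, take $i\in(k_2,k_3)$. Then $g_1$, $g_2$ and $g_3s_i/s_{k_2}$ are all $O(G_{ij})$.
Either way, \eqref{eq:lagrange} gives $\kappa'=O(G_{ij})$, contrary to \Cref{prop:cancel}.
So $G$ is not monomial in $s$.
By transposition, it is not monomial in $t$ either.

In particular $g_2\not\asymp g_3$, for otherwise $G$ would be monomial in $s$ with $e=1$.
Hence, by \eqref{eq:lagrange}, either $\max(g_2,g_3)=O(g_1)$ or $|y_0|\approx\max(g_2,g_3)$.
In both cases, for $i\in(k_1,k_2)$ we have
\[
\kappa'\asymp\max\Bigl(g_1\frac{s_{k_2}}{s_i},\ g_2,\ g_3\Bigr).
\]
By homogeneity, the same term attains the maximum for all $j$.
This term is $G_{kj}$, for some $k\in\{k_1,k_2,k_3\}$, times a factor that does not depend on $j$.
On the other hand, \Cref{prop:cancel} gives $\kappa'\approx\kappa$, and $\kappa$ is $t_j^f$ times a function of $i$ for some $f\in\{-1,0,1\}$.
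So $G_{kj}/t_j^f$ has the same order of magnitude for all $j$.
That is, $G$ is monomial in $t$.
This contradiction completes the proof.\qed

\section{Problems and remarks}
\begin{itemize}
\item We have not shown that $O(\log n)$ in \Cref{cor:log} can be replaced by a constant, as asked in \cite{mrr}.
\Cref{thm:main} allows repeated sets, so by linear programming duality one of two cross-intersecting families has a fractional line transversal of bounded weight.
The usual rounding argument needs weak $\varepsilon$-nets, which do not exist for lines \cite{cgh}.

\item Because of the appeal to compactness, the proof gives no explicit value of $K$, $c$ or $C$.
For each $K$, the statement of \Cref{thm:array} is a first-order sentence about the reals, so the least valid $K$ is computable in principle.
It would be interesting to have a reasonable bound.

\item Projecting to $\R^3$ shows that, for any two cross-intersecting families in $\R^d$ with $d\ge3$, some $(d-2)$-flat meets a $c$-fraction of one of them.
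We do not know the least dimension of a flat for which such a statement holds when $d$ is large.

\item \Cref{thm:main} and \Cref{thm:array} are equivalent.
Indeed, the convex hulls of the rows and of the columns of an array are cross-intersecting.
So some line meets $cK$ rows or $cK$ columns of every $K\times K$ array of points in $\R^3$.
\end{itemize}

\end{document}
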